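# On Wave Maps with Large Critical Besov Norm

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study wave maps from $\mathbb R^{1+n}$, $n\ge2$, into a compact manifold, with data of arbitrarily large norm $E$ in $\dot B^{n/2}_{2,\infty}\times\dot B^{n/2-1}_{2,\infty}$. We show that a solution stays smooth, and that this norm grows by at most a fixed factor, as long as its norm in $\dot B^0_{\infty,\infty}\times\dot B^{-1}_{\infty,\infty}$ is below $E^{-C}$. We deduce global regularity and scattering for large data of which a single directional derivative is small. The proof solves the division problem by means of fluxes through Lipschitz hypersurfaces and uses no gauge transformation.

## 1. Introduction

Let $n\ge2$, and let $M$ be a smooth compact manifold without boundary, isometrically embedded in a Euclidean space. We write $\partial=(\partial_t,\nabla)$ and raise Greek indices with $\mathrm{diag}(1,-1,\dots,-1)$, so that $\Box=\partial^\alpha\partial_\alpha$. A wave map $\phi:\mathbb R^{1+n}\to M$ solves
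$$\Box\phi^a=G^a_{bc}(\phi)\,\partial^\alpha\phi^b\partial_\alpha\phi^c. \tag{1.1}$$
Here $G$ is the second fundamental form, extended to a smooth compactly supported function that is symmetric in $b,c$. Its values are normal to $M$, so
$$G^b_{ac}(\phi)\,\partial_\alpha\phi^b=0. \tag{1.2}$$
We call a solution *classical* if it is smooth and, at each time, equal to a fixed $p\in M$ outside a compact set. Classical data generate a classical solution, which continues as long as $\|\partial\phi\|_{L^\infty}$ is bounded.

The norms of $\partial\phi$ in $\dot B^{n/2-1}_{2,q}$ are invariant under the scaling of (1.1), and they become weaker as $q$ increases. Small data global existence for $q=1$ is due to Tataru [15], who introduced null frame spaces to solve the division problem. For the sphere, Candy and Herr [3] gave a second solution, based on $U^2$ and bilinear restriction estimates; see [2] for a recent counterpart for Schrödinger equations. The case $q=2$ was settled by Tao [13] for spheres, by Krieger [9] for the hyperbolic plane, and by Tataru [16] for general targets. Equivariant solutions of infinite critical Sobolev norm were constructed by Germain [6] and by Chiodaroli and Krieger [5].

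For large data in dimension two, Sterbenz and Tataru [12] proved regularity of solutions that are *dispersed*, meaning small in $L^\infty_t\dot B^0_{\infty,\infty}$ in terms of their energy. Their argument is an induction on the conserved energy, and no such quantity is available at the critical level when $n\ge3$.

In this paper we treat $q=\infty$ in every dimension, with no smallness of the critical norm. Suppose that $E\ge2$ and
$$\|\partial\phi(0)\|_{\dot B^{n/2-1}_{2,\infty}}\le E,\qquad \sup_{0\le t<T}\|\partial\phi(t)\|_{\dot B^{-1}_{\infty,\infty}}\le E^{-C_*}, \tag{1.3}$$
where $C_*=C_*(n,M)$. Theorem 2.4 shows that $\phi$ extends beyond $T$ and that its critical norm stays below $CE$. The critical norm is assumed bounded only at time zero, and the threshold is polynomial. Unlike [12], we include the time derivative in the dispersion hypothesis.

Theorem 2.5 gives a condition on the data alone under which (1.3) holds for all time. In particular, the solution is global and scatters if, for one unit vector $\mathbf e$,
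$$\|\partial\phi(0)\|_{\dot B^{n/2-1}_{2,\infty}}\le E,\qquad \|\mathbf e\cdot\nabla\partial\phi(0)\|_{\dot B^{n/2-2}_{2,\infty}}\le E^{-C}. \tag{1.4}$$
Such data resemble the slowly varying Navier–Stokes data of [4]. For classical data and compact targets, the case $E=2$ contains small data regularity for every $q$. We do not determine the best exponents, and we do not know whether the threshold in (1.3) has to depend on $E$.

The proof has three ingredients. The first is the solution space. When $q=\infty$, every dyadic block of lower frequency may rotate a wave by a fixed angle, so one cannot expect bounds in $U^2$ or $V^2$. We measure instead the flux of $|u|^2$ through Lipschitz hypersurfaces, where $u$ is an angular piece of the solution. This is a variant of the null frame energies of [15], and it is related to the physical space proofs of bilinear estimates in [7, 8, 10, 17].

The second ingredient is a small power loss at low modulations and small angles. At fine scales this loss absorbs all large constants, while at coarse scales dispersion makes the nonlinearity small. The third is a version of Tao's inverse theorem [14] for our spaces. It also gives a weak form of Wolff's estimate [18], whose use for dispersed solutions goes back to [12].

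We take the antisymmetric paradifferential form of (1.1), frequency envelopes and the type of gain in Lemma 3.5 from [12, 13]. Composition estimates and difference estimates in a weaker norm follow the pattern of [16]. The treatment of null forms by duality follows [3].

Section 2 defines the spaces and derives the main results from three estimates. These are proved in Sections 3, 4 and 6. Section 5 contains the basic theory of the flux norms, and Section 7 the inverse theorem.

### 1.1. Notation

The constants $C,c>0$ and those implicit in $\lesssim$ depend only on $n$ and $M$, and may change from line to line. The letters $\lambda,\mu,\nu,d$ denote dyadic numbers, and we round to dyadic values where needed. Integrals and norms $\|\cdot\|_p$ are over $\mathbb R^{1+n}$ unless indicated, and $L^pL^q=L^p_tL^q_x$.

We write $u_\lambda=P_\lambda u$ for the spatial Littlewood–Paley pieces. A function has *frequency* $\lambda$ if its Fourier support lies in $\lambda/2\le|\xi|\le2\lambda$. The *modulation* of $(\tau,\xi)$ is $||\tau|-|\xi||$, and its *velocity* is $-\mathrm{sgn}(\tau)\xi/|\xi|$.

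Fix an even cutoff $0\le\varphi\le1$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Let $Q_{\ge d}$ have symbol $\prod_\pm(1-\varphi((\tau\pm|\xi|)/d))$, and set $Q_{<d}=1-Q_{\ge d}$ and $Q_d=Q_{<2d}-Q_{<d}$. These operators are uniformly bounded on $L^pL^2$. Finally, $u^\nu$ is the space-time truncation of $u$ with symbol $\varphi(|(\tau,\xi)|/\nu)$.

## 2. A solution to the division problem for large data

### 2.1. Definition of the flux norms

For $\omega\in\mathbb S^{n-1}$ and $0<\rho\le1/10$, let
$$V(\omega,\rho)=\{r\omega':\omega'\in\mathbb S^{n-1},\ |\omega'-\omega|\le\rho,\ |r-1|\le\rho^2\}.$$
Let $\mathcal A(\omega,\rho)$ consist of the Lipschitz functions $a:\mathbb R^{1+n}\to[0,1]$ with $(\partial_t+v\cdot\nabla)a\ge0$ for all $v\in V(\omega,\rho)$. With $L=\partial_t+\omega\cdot\nabla$, define
$$\|u\|_{Y(\omega,\rho)}^2=\sup_{a\in\mathcal A(\omega,\rho)}\int|u|^2\,La .$$
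This norm is translation invariant, monotone in $|u|$, and dominates $L^\infty L^2$.

Fix a large constant $K$, determined in Section 5, and a dyadic $d_*\le(10K)^{-2}$. Given $d\le d_*\lambda$, put $\theta=(d/\lambda)^{1/2}$. Let $\omega$ range over a maximal $\theta$-separated subset of the sphere, with a standard partition of unity $\psi_\omega$ supported within $2\theta$ of $\omega$. Let $\psi$ be an even bump on $[-1,1]$ whose integer translates sum to $1$. For integers $K/8\le|j|\le8K$, let $P_R$ have symbol
$$\psi(K\tau/\lambda-j)\ \psi_\omega(-\mathrm{sgn}(\tau)\xi/|\xi|)\ \varphi((|\tau|-|\xi|)/d).$$
We call its support $R$ a *plank of level $d$*, and write $Y_R=Y(\omega,K\theta)$ and $\mathcal A_R=\mathcal A(\omega,K\theta)$. On $R$,
$$|\tau+\omega\cdot\xi|\lesssim d,\qquad|\xi^\perp|\lesssim\theta\lambda, \tag{2.1}$$
uniformly in $K$, where $\perp$ refers to $\omega$. The kernels of the $P_R$ are bounded in $L^1$, and $\sum_RP_Ru=Q_{<d}u$ if $u$ has frequency $\lambda$.

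### 2.2. The solution space

Set $\sigma=1/100$, $\ell=4(n+3)$ and $\delta=\sigma/(4\ell)$. For $u$ of frequency $\lambda$, let
$$X_d(u)=d^{1/2}\|Q_{\ge d}u\|_2,\qquad Y_d(u)^2=\sum_{R\text{ of level }d}\|P_Ru\|_{Y_R}^2,\qquad N_d=X_d+(d/\lambda)^\sigma Y_d,$$
with $Y_d=0$ for $d>d_*\lambda$. For $0\le\beta\le\sigma$, define
$$\|u\|_{\lambda,\beta}=\lambda^{n/2}\Big(\|u\|_{L^\infty L^2}+\sup_d\,(1+\lambda/d)^{-\beta}N_d(u)\Big).$$
Writing $\|u\|_{\lambda,\beta}$ always implies that $u$ has frequency $\lambda$. These norms control $L^\infty$, are lower semicontinuous, and are invariant under translation, conjugation and scaling. In particular, convolution with an integrable kernel is bounded, and
$$\|(u-u^\nu)_\mu\|_{\mu,\beta}\lesssim\min(\mu^{-1},\nu^{-1})\,\|\partial u_\mu\|_{\mu,\beta}. \tag{2.2}$$
We put
$$\|u\|_S=\sup_\mu\mu^{-1}\|\partial u_\mu\|_{\mu,\sigma}.$$
Functions without frequency localisation will always be a constant plus the uniformly convergent sum of their dyadic pieces, and regular enough in $x$ to justify dyadic expansions.

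Let $g=(g^a_{bc})$ and $\Theta=(\Theta^c)$ be real, with
$$\|g\|_\infty+\|g\|_S+\|\Theta\|_S\le F,\qquad\sup_\mu\|\Theta_\mu\|_\infty\le\epsilon. \tag{2.3}$$
They define the antisymmetric matrices
$$(A^\alpha_\nu)_{ab}=(g^a_{bc}-g^b_{ac})^\nu\,\partial^\alpha(\Theta^c)^\nu,\qquad\|A_\nu\|_\infty\lesssim F^2\nu .$$

**Theorem 2.1.** *There is $C_1$ with the following property. Assume (2.3) with $F\ge2$ and $\epsilon\le F^{-C_1}$. Let $\chi=1_{[0,T]}(t)$ and $\nu_0=2^{-20}\lambda$, and suppose that*
$$\Box u_\lambda=\chi P_\lambda(2A^\alpha_{\nu_0}\partial_\alpha u+f),\qquad\chi f_\lambda\in L^1L^2 .$$
*Suppose also that $\|\partial u_\mu\|_{\mu,\delta}\le\lambda B$ for $\lambda/4\le\mu\le4\lambda$, and that $|\int\chi f\cdot v|\le\epsilon B\lambda^{1-n}\|v\|_{\lambda,\sigma}$ for all $v$. Then*
$$\|\partial u_\lambda\|_{\lambda,\delta}\le C\lambda^{n/2}\|\partial u_\lambda(0)\|_{L^2_x}+F^{-1}\lambda B .$$

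The next estimate handles $f$. For fixed $\lambda$, call a function $h$ *high* if $h=\sum h_\mu$ and $\|h_\mu\|_{\mu,\sigma}\le\min(1,\mu/\lambda)^{1/4}$.

**Proposition 2.2.** *Let $\|u\|_S,\|u'\|_S\le1$ and $\sup_\mu\|u_\mu\|_\infty\le\epsilon$. Assume one of the following.*

1. *$g$ is high.*
2. *$u$ and $u'$ are high, $g$ has Fourier support in $|\xi|\le\lambda/100$, and $\|g\|_\infty+\|g\|_S\le1$.*

*Then, for $v$ with compact support in time,*
$$\Big|\int g\,\partial^\alpha u\,\partial_\alpha u'\,v\Big|\lesssim\epsilon^c\lambda^{1-n}\|v\|_{\lambda,\sigma}.$$
*This remains true if the bounds on either $g_\mu$ or $u'_\mu$ are relaxed by the factor $(\mu/\lambda)^{1/4}$ for $\mu>\lambda$.*

Let $W(s)=\min(s^{1/4},s^{-2})$. An *envelope* is a positive sequence with $c_\lambda\ge W(\lambda/\mu)c_\mu$ for all $\lambda,\mu$.

**Proposition 2.3.** *Let $c_\mu\le E$ be an envelope, $E\ge2$, and let $\|\partial\Theta_\mu\|_{\mu,\delta}\lesssim\mu c_\mu$. If $G$ is smooth and bounded with all its derivatives, then $\|\partial P_\mu G(\Theta)\|_{\mu,\sigma}\lesssim_GE^C\mu c_\mu$.*

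### 2.3. Dispersed wave maps

**Theorem 2.4.** *There is $C_*=C_*(n,M)$ such that every classical wave map on $[0,T)$ satisfying (1.3), with any $E\ge2$, has the following properties.*

1. *If $T<\infty$, then $\phi$ extends smoothly beyond $T$. In all cases, for $1\le q\le\infty$ and $\frac n2-\frac14<s<\frac n2+2$,*
$$\sup_{0\le t<T}\|\partial\phi(t)\|_{\dot B^{s-1}_{2,q}}\lesssim_s\|\partial\phi(0)\|_{\dot B^{s-1}_{2,q}}.$$
2. *If $\phi'$ is a second such solution, with the same value $p$ at infinity, then*
$$\sup_{0\le t<T}\|\partial(\phi-\phi')(t)\|_{\dot B^{n/2-5/4}_{2,\infty}}\lesssim\|\partial(\phi-\phi')(0)\|_{\dot B^{n/2-5/4}_{2,\infty}}.$$
3. *If $T=\infty$, there is a free wave $\phi_+$ with $\|\partial(\phi-\phi_+)(t)\|_{\dot B^{n/2-1}_{2,1}}\to0$ as $t\to\infty$.*

*The implicit constants do not depend on $E$.*

*Proof.* (1) We may assume that $\phi$ is not constant. Define the envelope
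$$c_\lambda=\sup_\mu W(\lambda/\mu)\,\mu^{n/2-1}\|\partial\phi_\mu(0)\|_{L^2_x}\le E .$$
It is comparable to $W(\lambda)$, with constants depending on the data. For $I=[0,T']$ with $T'<T$, let $\Phi$ equal $\phi$ on $I$ and continue as a free wave on both sides. Put
$$\mathcal N(T')=\sup_\lambda(\lambda c_\lambda)^{-1}\|\partial\Phi_\lambda\|_{\lambda,\delta}.$$
The right side of (1.1) is bounded in $L^1_x\cap H^k_x$ for every $k$, locally in time. Hence Lemma 3.1(iv) shows that $\mathcal N$ is continuous and that $\mathcal N(0)\lesssim1$. We show that $\mathcal N\le2C_0$ implies $\mathcal N\le C_0$ for a suitable fixed $C_0$.

The free continuation need not be dispersed, so we also use
$$\Theta=p+\sum_\mu(1-\mu\operatorname{dist}(t,I))_+\Phi_\mu,$$
which equals $\phi$ on $I$. The cutoffs are averages of indicators of intervals, and their derivatives are $\mu$ times differences of indicators. Thus $\|\partial\Theta_\mu\|_{\mu,\delta}\lesssim\mu c_\mu$ by Lemma 3.1(iii). The free flow at frequency $\mu$ is bounded on $L^\infty$ for times $O(1/\mu)$, so $\|\Theta_\mu\|_\infty\lesssim E^{-C_*}$. With $g=G(\Theta)$, Proposition 2.3 gives (2.3) with $F=E^C$ and $\epsilon\lesssim E^{-C_*}$.

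Fix $\lambda$, and put $\nu=\nu_0$, $h=g-g^\nu$ and $\Psi=\Theta-\Theta^\nu$. Abbreviate
$$g[u,v]^a=g^a_{bc}\,\partial^\alpha u^c\partial_\alpha v^b,\qquad g^*[u,v]^a=g^b_{ac}\,\partial^\alpha u^c\partial_\alpha v^b .$$
By (1.2), on $I$ we have $\Box\Phi=2A_\nu^\alpha\partial_\alpha\Phi+f$, where
$$f=h[\Theta,\Theta]-2h^*[\Theta^\nu,\Theta]+g^\nu[\Psi,\Psi]-g^\nu[\Theta^\nu,\Theta^\nu].$$
The last term is annihilated by $P_\lambda$. In the others, split each factor at spatial frequency $\lambda/100$. Every contribution to $f_\lambda$ has a factor above this frequency, whose pieces are $O(E^Cc_\lambda(\mu/\lambda)^{1/4})$. At least one other differentiated factor is dispersed. Also, $h$ and $\Psi$ are multiples of high functions, by (2.2). Proposition 2.2 gives
$$\Big|\int1_If\cdot v\Big|\lesssim E^{C-cC_*}c_\lambda\lambda^{1-n}\|v\|_{\lambda,\sigma}. \tag{2.4}$$
For large $C_*$, Theorem 2.1 applies with $B=CC_0c_\lambda$ and yields $\mathcal N\le C+CC_0/F$. We are free to enlarge the exponent in $F$, so this is at most $C_0$.

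Therefore $\lambda^{n/2-1}\|\partial\phi_\lambda(t)\|_{L^2_x}\lesssim c_\lambda$ on $[0,T)$. Young's inequality gives the Besov bounds. Moreover $\|\partial\phi\|_{L^\infty}\lesssim\sum\lambda c_\lambda<\infty$, so the solution continues.

(2) Let $u=\Phi-\Phi'$, and let $B_0$ be the least constant with $\|\partial u_\mu\|_{\mu,\delta}\le B_0\mu^{5/4}$ for all $\mu$. It is finite by Lemma 3.1(iv). On $I$ we have $G(\phi)-G(\phi')=\Gamma:=\tilde G(\Theta,\Theta')u$, with $\tilde G$ smooth and bounded with its derivatives. Proposition 2.3, Theorem 3.2 and Corollary 3.3 give $\|\Gamma_\mu\|_{\mu,\sigma}\lesssim E^CB_0\mu^{1/4}$.

Form $A_\nu$ from $g$ and $\bar\Theta=(\Theta+\Theta')/2$. On $I$, (1.2) gives $g^b_{ac}\partial u^b=-\Gamma^b_{ac}\partial\Theta'^b$. Hence $\Box u=2A^\alpha_\nu\partial_\alpha u+f$ on $I$, with
$$f=2h[\bar\Theta,u]+2g^\nu[\bar\Theta-\bar\Theta^\nu,u]+\Gamma[\Theta',\Theta']-2h^*[\bar\Theta^\nu,u]-2\Gamma^*[\bar\Theta^\nu,\Theta'].$$
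After division by $E^CB_0\lambda^{1/4}$, both $u$ and $\Gamma$ are high in the relaxed sense. Every term has a dispersed differentiated factor. Thus (2.4) holds with $B_0\lambda^{1/4}$ in place of $c_\lambda$. Theorem 2.1 gives $B_0\le C\|\partial u(0)\|_{\dot B^{n/2-5/4}_{2,\infty}}+B_0/2$.

(3) Since $\sum_{\nu\le\lambda}c_\nu\nu^{-\delta}<\infty$, we may sum (4.1) below over all $\nu\le\nu_0$. Together with (2.4), this gives $|\int\Box\Phi_\lambda\cdot v|\le C_{\phi,\lambda}\|v\|_{\lambda,0}$, uniformly in $T'$.

Take $v=\sum_k1_{I_k}v_k$, with disjoint intervals $I_k$ and free half-waves $v_k$. Lemma 3.1(iii), applied to the vectors $(1_{I_k})$ and $(v_k)$, shows that $\|v\|_{\lambda,0}^2\lesssim\lambda^n\sum\|v_k(0)\|^2_{L^2_x}$. By duality, $e^{\mp it|\nabla|}(\partial_t\pm i|\nabla|)\phi_\lambda$ has finite quadratic variation, so it converges in $L^2_x$. We sum over $\lambda$ using $\sum c_\lambda<\infty$. ∎

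### 2.4. Global regularity for large data

Write $\Delta_yf=f(\cdot+y)-f$. The following quantity is small when the data have an approximate period at every scale:
$$\mathcal D=\sup_\lambda\ \inf_{|y|\ge1/\lambda}\lambda^{1/4}\|\Delta_y\partial\phi(0)\|_{\dot B^{n/2-5/4}_{2,\infty}}.$$

**Theorem 2.5.** *There is $C=C(n,M)$ with the following property. If $E\ge2$ and classical data satisfy $\|\partial\phi(0)\|_{\dot B^{n/2-1}_{2,\infty}}\le E$ and $\mathcal D\le E^{-C}$, then the solution is global and smooth, and Theorem 2.4 applies in both time directions. In particular this holds under (1.4), with a larger $C$.*

*Proof.* Suppose that (1.3) holds on $[0,T)$. Fix $\lambda$ and a nearly optimal $y$, and apply Theorem 2.4(2) to $\phi$ and its translate. This gives $\lambda^{n/2-1}\|\Delta_y\partial\phi_\lambda(t)\|_{L^2_x}\lesssim E^{-C}$.

The set of $|\xi|\le2\lambda$ with $|e^{iy\cdot\xi}-1|\le\kappa$ has measure $O(\kappa\lambda^n)$. By Cauchy–Schwarz and Theorem 2.4(1),
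$$\lambda^{-1}\|\partial\phi_\lambda(t)\|_{L^\infty_x}\lesssim\kappa^{-1}E^{-C}+\kappa^{1/2}E .$$
For $\kappa=E^{-C/2}$ and large $C$, this is at most $\frac12E^{-C_*}$. The same computation applies at $t=0$. By continuity, (1.3) holds throughout the lifespan, which is therefore infinite.

If the second norm in (1.4) equals $\epsilon_1$, take $y=\mathbf e/\lambda$. Then $\mu^{n/2-1}\|\Delta_y\partial\phi_\mu(0)\|_{L^2_x}\lesssim\min(\epsilon_1\mu/\lambda,E)$, so $\mathcal D\lesssim\epsilon_1^{1/4}E^{3/4}$. ∎

*Remark 2.6.* A polynomial threshold is necessary in (1.4) when $n\ge3$ and $M=\mathbb S^2$. Choose classical data that agree, on a large ball, with the data of a two-dimensional blow-up solution from [11]. Now replace $x_n$ by $\kappa x_n$, with $\kappa\to0$. The solution still blows up, by finite speed of propagation, while the two norms in (1.4) are $O(\kappa^{-1/2})$ and $O(\kappa^{1/2})$.

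## 3. Multilinear estimates

### 3.1. Properties of the solution space

We use the results of Section 5, which depend only on the definitions.

**Lemma 3.1.** *Let $u$ have frequency $\lambda$, and let $\lambda_0\approx\lambda$.*

*(i) $Y_d(u)\lesssim d^{1/2}\|u\|_2$ and $\|Q_du\|_{\lambda,0}\lesssim\lambda^{n/2}d^{1/2}\|Q_du\|_2$.*

*(ii) If $g$ has Fourier support in $|(\tau,\xi)|\le d/100$, then*
$$N_d(P_{\lambda_0}(gu+f))\lesssim\|g\|_\infty N_{d/16}(u)+d^{1/2}\|f\|_2 .$$

*(iii) If $\|(g(\cdot+z)-g)u\|_2\le B|z|^{1/2}$ for all $z\in\mathbb R^{1+n}$, then*
$$\|P_{\lambda_0}(gu)\|_{\lambda_0,\beta}\lesssim\|g\|_\infty\|u\|_{\lambda,\beta}+\lambda^{n/2}B .$$
*Here $gu$ may be a scalar product of $\ell^2$-valued functions. In particular, indicators of time intervals are bounded multipliers.*

*(iv) $\|\partial u\|_{\lambda,0}\lesssim\lambda^{n/2}(\|\partial u(0)\|_{L^2_x}+\|\Box u\|_{L^1L^2})$.*

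*Proof.* Part (i) follows from Lemma 5.3(b), orthogonality and Bernstein's inequality.

For (ii), write $u=\sum P_{R'}u+Q_{\ge d/16}u$ with planks of level $d/16$. The last term is treated like $f$, by (i). The product $gQ_{<d/16}u$ has modulation below $d$ and does not contribute to $X_d$. If $P_R(gP_{R'}u)\ne0$ for a plank $R$ of level $d$, then $|\omega-\omega'|\le10\theta$. So (5.2) bounds its $Y_R$ norm by $C\|g\|_\infty\|P_{R'}u\|_{Y_{R'}}$. For $d>d_*\lambda_0$ only the argument for $X_d$ is needed.

For (iii), apply (ii) to $g^{cd}u$, with remainder $f=(g-g^{cd})u$ of norm $O(Bd^{-1/2})$. For free waves, (iv) is Lemma 5.3(c). The general case follows from Duhamel's formula and (iii). ∎

### 3.2. Product estimates

**Theorem 3.2.** *Let $\lambda_1\le\lambda_2$ and $\|u_i\|_{\lambda_i,\beta_i}\le1$. Put $w=P_{\lambda_0}(u_1u_2)$, $\mu=\min(\lambda_0,\lambda_1)$ and $m=d/(d+\mu)$. Then*
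$$\lambda_0^{n/2}N_d(w)\lesssim\Big(\frac{\lambda_0}{\lambda_2}\Big)^{n-2/3}m^{1/5}\Big(1+\frac{\lambda_0}{d+\mu}\Big)^{\beta_2}. \tag{3.1}$$
*Moreover $\|w\|_{\lambda_0,\beta_2}\lesssim(\lambda_0/\lambda_2)^{n-2/3}$.*

*Proof.* The $L^\infty L^2$ bound is Bernstein's inequality, so we prove (3.1).

Let $d\gg\lambda_1$. If $\lambda_0\approx\lambda_2$, apply Lemma 3.1(ii) with $g=u_1^{cd}$. The rest of $u_1$ has $L^2L^\infty$ norm $O(d^{-1/2})$. If $\lambda_0\ll\lambda_2$, then $Y_d(w)=0$, one input has modulation $\gtrsim d$, and Bernstein's inequality suffices.

Now let $d\lesssim\lambda_1$, and put $r=\lambda_1/\mu\approx\lambda_2/\lambda_0$. We omit the common factor $(\lambda_1\lambda_2)^{-n/2}$ and prove
$$\|Q_dw\|_2\lesssim\mu^{n/2}d^{-1/2}m^{1/5}r^{2/3}(\lambda_2/\lambda_1)^{\beta_2}. \tag{3.2}$$
Summing over larger modulations then bounds $X_d$. Summing over smaller ones bounds $Y_d$, by Lemma 3.1(i). For the latter step we may assume $w\in L^2$, by a time cutoff and lower semicontinuity.

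Set $\alpha=(d(d+\mu))^{1/2}/\lambda_1$, $\theta=c\alpha/K$ and $d_0=\theta^2\lambda_1$. Then
$$\alpha^{-2}\le r^2/m,\qquad d/r\lesssim d_0\ll d,\qquad(\mu\alpha)^{-1/2}=d^{-1/2}m^{1/4}r^{1/2}.$$

*Inputs of modulation at least $d_0$.* Suppose that three frequencies sum to zero and have modulations $O(D)$, with $D\ll\mu$. Then one spatial length is within $O(D)$ of the sum of the other two. Hence all three spatial frequencies lie within angle $O((D/\mu)^{1/2})$ of one line. Decompose into double cones of this aperture, use Bernstein's inequality at the lowest frequency, and sum by Cauchy–Schwarz. The usual $L^2\times L^\infty L^2\to L^2$ constant $\mu^{n/2}$ then improves by $\min(1,D/\mu)^{1/4}$.

Apply this to $Q_{d'}u_1\,Q_{<2d'}u_2$ and $Q_{<d'}u_1\,Q_{d'}u_2$, with $D=\max(d,d')$. The sum over $d'\ge d_0$ is
$$\lesssim\mu^{n/2}m^{1/4}d_0^{-1/2}(r^2/m)^\sigma(\lambda_2/\lambda_1)^{\beta_2},$$
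which is acceptable.

*The term $Q_{<d_0}u_1\,Q_{<d_0}u_2$.* Decompose both factors into planks of angular size $\theta$. The sum of two null vectors with velocities $\omega_1,\omega_2$ has Minkowski square of absolute value $|\xi_1||\xi_2||\omega_1-\omega_2|^2$. For the output this square is $\approx d(d+\lambda_0)$. So only pairs with $|\omega-\omega'|\approx\alpha$ contribute, and each plank has $O(1)$ partners.

Lemma 5.2 and Cauchy–Schwarz bound the sum of the norms of $P_{\lambda_0}(P_Ru_1\,P_{R'}u_2)$ by
$$C\mu^{(n-1)/2}\alpha^{-1/2}(r^2/m)^{4\sigma},$$
which is acceptable. If $\lambda_2\approx\lambda_1$, then $Q_{<d_0}$ acts on $R'$ by an integrable kernel, and we are done. If $\lambda_2\gg\lambda_1$, we must also estimate $P_Ru_1\,P_{R'}Q_{\ge d_0}u_2$. Here we use $\|P_Ru_1\|_\infty\lesssim\mu^{n/2}\theta^{1/2}\|P_Ru_1\|_{Y_R}$, with $\theta^2\approx m$. The sum is $O(\mu^{n/2}m^{1/4-3\sigma}d^{-1/2}(\lambda_2/\lambda_1)^{\beta_2})$. ∎

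**Corollary 3.3.** *For $\lambda_0\approx\lambda$ and $12\le q\le\infty$,*
$$\|P_{\lambda_0}(gv)\|_{\lambda_0,\beta}\lesssim(\|g\|_\infty+\|g\|_S)\|v\|_{\lambda,\beta}, \tag{3.3}$$
$$\lambda^{n/q}\|v\|_q+\|v\|_{L^qL^\infty}\lesssim\lambda^{-1/q}\|v\|_{\lambda,\sigma}. \tag{3.4}$$

*Proof.* In (3.3) only frequencies $\mu\lesssim\lambda$ of $g$ matter. To estimate $N_d$, let $\nu=c\min(d,\lambda)$. Lemma 3.1(ii) handles $g^\nu$. The pieces of $g-g^\nu$ with $\mu\lesssim d$ have summable norms by (2.2), so Theorem 3.2 applies. The pieces with $\mu\gg d$ are summed using the factor $m^{1/5}$ in (3.1).

For (3.4), let $\lambda=1$ and $\|v\|_{1,\sigma}=1$, and cut off in time. By (3.1) and Bernstein's inequality,
$$\|Q_dP_\mu|v|^2\|_6\lesssim d^{-1/6}m^{1/5}\mu^{5n/6-2/3}.$$
This is summable over all $d$ and $\mu\lesssim1$. Thus $\|v\|_{12}\lesssim1$, and the other bounds follow by interpolation and Bernstein's inequality. ∎

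### 3.3. Null form estimates

In this subsection and in Lemma 3.7 we assume that
$$\lambda_1\le\lambda_2,\qquad\|\partial u_i\|_{\lambda_i,\beta_i}\le\lambda_i\ \ (i=1,2),\qquad\beta_2\ge\delta .$$
For $w\in L^1L^2$, write $\mathcal T(u_1,u_2,w)=\int\partial^\alpha u_1\partial_\alpha u_2\,w$.

**Lemma 3.4.** *If $\|w\|_{\lambda_0,\beta_0}\le1$, then*
$$|\mathcal T|\lesssim\lambda_2^{1-n}\Big[\|u_1\|_{\lambda_1,\beta_1}\Big(\frac{\lambda_2}{\lambda_1}\Big)^{\beta_0+\beta_2}+\Big(\frac{\lambda_1}{\lambda_2}\Big)^{1/4}\Big]\qquad(\lambda_0\approx\lambda_2), \tag{3.5}$$
$$|\mathcal T|\lesssim\lambda_2^{1-n}(\lambda_2/\lambda_0)^{2/3}\qquad(\lambda_0\ll\lambda_2). \tag{3.6}$$

*Proof.* Scale to $\lambda_2=1$. If one factor has temporal frequency $\gtrsim H\gg1$, then so does a second. Put these two in $L^2_t$, the third in $L^\infty_t$, and the factor of lowest frequency in $L^\infty_x$. This gives $O(\lambda_1/H)$. So we may truncate all temporal frequencies at a large constant and use
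$$2\mathcal T=\int\Box w\,u_1u_2-\int\Box u_1\,u_2w-\int\Box u_2\,u_1w. \tag{3.7}$$
Decompose the factor carrying $\Box$ into modulations $d\lesssim1$. Use $\|Q_d\Box u\|_2\lesssim d\|Q_d\partial u\|_2$ for that factor, and (3.1) for the product of the other two. Let $\mu=\min(\lambda_0,\lambda_1)$ and $m=d/(d+\mu)$.

If $\lambda_0\approx1$, the first and third integrals are
$$\lesssim\|u_1\|_{\lambda_1,\beta_1}\sum_dm^{1/5-\sigma}(d+\mu)^{-\beta_0-\beta_2}\lesssim\|u_1\|_{\lambda_1,\beta_1}\mu^{-\beta_0-\beta_2}.$$
The second satisfies
$$\Big|\int\Box u_1\,u_2w\Big|\lesssim\mu^{1/3}\sum_{d\lesssim1}m^{1/5-\sigma}\lesssim\mu^{1/4}, \tag{3.8}$$
and this uses no derivative of $u_2$.

If $\lambda_0\ll1$, the second and third integrals are $O(\mu^{-2\sigma})$ in the same way. The first is $\lesssim\mu^{-2/3}\sum_{d\lesssim1}(d+\mu)m^{1/5-\sigma}\lesssim\mu^{-2/3}$. ∎

**Lemma 3.5.** *Let $\lambda_1\ll\lambda_3\le\lambda_4$ and $\|u_i\|_{\lambda_i,\beta_i}\le1$ for $i=3,4$, with one of $u_3,u_4$ in $L^1L^2$. Then $\mathcal T(u_1,u_2,u_3u_4)$ vanishes unless $\lambda_2\lesssim\lambda_4$, and*
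$$|\mathcal T(u_1,u_2,u_3u_4)|\lesssim\lambda_4^{1-n}\Big(\frac{\lambda_2}{\lambda_4}\Big)^{1/4}\Big(\frac{\lambda_1}{\lambda_3}\Big)^{1/12}\Big(\frac{\lambda_4}{\lambda_3}\Big)^{\beta_2+\beta_4}.$$

*Proof.* The vanishing follows from the spatial frequency supports. Scale to $\lambda_4=1$, and let $w=P_{\lambda_0}(u_3u_4)$. If $\lambda_1\approx\lambda_2$, then $\lambda_3\approx1$. Lemma 3.4 and Theorem 3.2 give the bound
$$\sum_{\lambda_0\lesssim\lambda_2}\lambda_2^{5/3-n}\lambda_0^{n-4/3}\lesssim\lambda_2^{1/3}.$$

Otherwise $\lambda_0\approx\lambda_2$. Put $\mu=\min(\lambda_0,\lambda_3)$, $D=(\lambda_1\mu)^{1/2}$ and $\kappa=\lambda_2^{n-2/3}\lambda_3^{-\beta_4}$. By (3.1) and Lemma 3.1(i),
$$\|w\|_{\lambda_0,0}\lesssim\kappa,\qquad\|Q_{<D}w\|_{\lambda_0,0}\lesssim\kappa(\lambda_1/\mu)^{1/10}.$$
By (3.5), $Q_{<D}w$ contributes $O(\lambda_2^{1-n}\kappa(\lambda_1/\mu)^{1/10}(\lambda_2/\lambda_1)^{\beta_2})$. For $Q_{\ge D}w$, Cauchy–Schwarz and (3.1) for $\partial u_1\partial u_2$ give the smaller bound $O(\lambda_2^{1-n}\kappa(\lambda_1/D)(\lambda_2/D)^{\beta_2})$. The claim follows because $\mu\approx\lambda_2\lambda_3$ and $\frac1{10}-\sigma>\frac1{12}$. ∎

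### 3.4. Gains from dispersion

The following is proved in Section 7.

**Proposition 3.6.** *(a) There is $p\in(1,2)$ with the following property. If $\|u_i\|_{\lambda_i,\sigma}\le1$, the temporal frequencies of the $u_i$ are $O(H)$, and $\lambda_0,\lambda_1,\lambda_2,d\in[1/H,H]$, then $\|Q_dP_{\lambda_0}(u_1u_2)\|_p\lesssim H^C$.*

*(b) Let $\mu\ll\lambda$, $0<\eta\le1/2$, $\|\partial u_1\|_{\mu,\sigma}\le\mu$ and $\|u_1\|_\infty\le\eta^C$. There is $b=b(t)\ge0$ with $\|b\|_{L^2(\mathbb R)}\lesssim\eta^{-C}$ such that, for all $u_2$, $\beta$ and $d$,*
$$d^{1/2}\|Q_d(u_1u_2)\|_2\lesssim\Big(\frac d{d+\mu}\Big)^{1/10}\Big[\eta\Big(1+\frac\lambda{d+\mu}\Big)^\beta\lambda^{-n/2}\|u_2\|_{\lambda,\beta}+\|bu_2\|_2\Big].$$

**Lemma 3.7.** *(a) Suppose that $\lambda_0,\lambda_1,\lambda_2\in[1/H,H]$, $\|w\|_{\lambda_0,\sigma}\le1$ and $\min_i\|u_i\|_\infty\le\epsilon$. Then $|\mathcal T|\lesssim H^C\epsilon^c$.*

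*(b) Let $\lambda_1=\mu\ll1\approx\lambda_2\approx\lambda_0$, $\beta_2=\delta$ and $\|u_1\|_\infty\le\eta^C$. There is $b(t)$, independent of $w$, with $\|b\|_{L^2(\mathbb R)}\lesssim\eta^{-C}$ and*
$$|\mathcal T|\lesssim\big(\eta\mu^{-\delta}+\eta^{-C}\log(1/\mu)\big)\|w\|_{\lambda_0,0}+\mu^{-\delta}\|bw\|_2 .$$

*Proof.* (a) Let $H'\gg H$. Truncating temporal frequencies at $H'$ costs $H^C/H'$. In (3.7), the modulations $d<1/H'$ cost $H^CH'^{-1/6}$, by (3.1).

For the remaining modulations, all multipliers have kernels of $L^1$ norm $O(H'^C)$. If $\Box$ falls on the small factor, interpolate that factor between $L^2$ and $L^\infty$ to estimate it in $L^{p'}$, and use Proposition 3.6(a) for the product. Otherwise, interpolate the product between $L^p$ and $L^\infty$ to estimate it in $L^2$. Both give $H'^C\epsilon^c$. Now optimise $H'$.

(b) Repeat the proof of (3.5), using Proposition 3.6(b) instead of (3.1) in the first and third integrals of (3.7). The third becomes $O(\mu^{-\delta}(\eta\|w\|_{\lambda_0,0}+\|bw\|_2))$. In the first use $\|bu_2\|_2\lesssim\eta^{-C}$, and the sum over $d$ produces the logarithm. All other terms are $O(\|w\|_{\lambda_0,0})$. ∎

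### 3.5. Proof of Proposition 2.2

Scale to $\lambda=1$ and $\|v\|_{1,\sigma}=1$. Let $\lambda_1\le\lambda_2$ be the frequencies of the differentiated factors. We first ignore dispersion.

In case (2), (3.3) bounds the pieces of $gv$, which have frequency $\approx1$. By Lemma 3.4, a dyadic term is $O(\lambda_1^{1/4-2\sigma})$ if $\lambda_2\approx1$. If $\lambda_1\approx\lambda_2\gg1$, it is $O(\lambda_2^{1-n+2/3+1/4})=O(\lambda_2^{-1/12})$.

In case (1), consider $g_\mu$, and put $\lambda_3=\min(\mu,1)$, $\lambda_4=\max(\mu,1)$ and $\kappa=\lambda_3^{1/4-2\sigma}\lambda_4^{5/4-n+2\sigma}$. If $\lambda_1\ll\lambda_3$, Lemma 3.5 gives $O(\kappa(\lambda_1/\lambda_3)^{1/12}(\lambda_2/\lambda_4)^{1/4})$. If $\lambda_1\gtrsim\lambda_3$, apply Theorem 3.2 to $P_{\lambda_0}(g_\mu v)$.

- If $\lambda_0\approx\lambda_2$, then both are $\approx\lambda_4$, and (3.5) gives $O(\kappa)$ after summation in $\lambda_1$.
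- If $\lambda_0\ll\lambda_2$, then $\lambda_1\approx\lambda_2\gtrsim\lambda_4$, and (3.6) gives $O(\kappa(\lambda_4/\lambda_2)^{1/12}(\lambda_0/\lambda_4)^{2/3})$.

In both cases, the terms with a frequency outside $[1/H,H]$ therefore sum to $O(H^{-c})$. In the remaining terms, decompose the undifferentiated product into frequencies $\lambda_0\lesssim H$. By Lemma 3.4 and Lemma 3.7(a), each piece is $O(H^C\min(\lambda_0^{2/3},\lambda_0^{-C}\epsilon^c))$. Their sum is $O(H^C\epsilon^c)$, and we optimise $H$. ∎

## 4. Proof of Theorem 2.1

Normalise $\lambda=B=1$, replace $u$ by $\sum_{1/4\le\mu\le4}u_\mu$, and put $D=\|\partial u_1(0)\|_{L^2_x}$. For $v$ of frequency comparable to $1$, write $|||v|||_\beta=\sum_\mu\|v_\mu\|_{\mu,\beta}$.

### 4.1. One scale of the connection

**Lemma 4.1.** *For $\nu\le\nu_0$ and $v$ with compact support in time, let*
$$I_\nu(v)=\int v\cdot(A^\alpha_\nu-A^\alpha_{\nu/2})\,\partial_\alpha u .$$
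*Then*
$$|I_\nu(v)|\lesssim F\nu^{-\delta-\beta}\,|||v|||_\beta\ \sup_{\mu\le4\nu}\mu^{-1}\|\partial\Theta_\mu\|_{\mu,\sigma}\qquad(\beta=0,\delta), \tag{4.1}$$
$$|I_\nu(v)|\lesssim F^2\nu^{-C}\epsilon^c\,|||v|||_\delta. \tag{4.2}$$
*If $\eta\le1/2$ and $\epsilon\le\eta^C$, there is $b_\nu(t)$, independent of $v$, with $\|b_\nu\|_{L^2(\mathbb R)}\lesssim\eta^{-C}$ and*
$$|I_\nu(v)|\lesssim F^2\big[(\eta\nu^{-\delta}+\eta^{-C}\log(1/\nu))\,|||v|||_0+\nu^{-\delta}\|b_\nu v\|_2\big]. \tag{4.3}$$

*Proof.* With $h=g^\nu-g^{\nu/2}$ and $U=\Theta^\nu-\Theta^{\nu/2}$, the integral is a sum of terms
$$\mathcal T(U_\mu,u,g^{\nu/2}v)\quad\text{and}\quad\mathcal T(\Theta^\nu_\mu,u,h_{\mu'}v),\qquad\mu,\mu'\le4\nu .$$
By (2.2), the norms of $U_\mu$ and $h_{\mu'}$ gain factors $\mu/\nu$ and $\mu'/\nu$.

By (3.3) and (3.5), the first term obeys (4.1) with an extra factor $(\mu/\nu)^{1/4}$. The second obeys (4.1) with an extra factor $(\mu\mu'/\nu^2)^{1/12}$. Here we use Lemma 3.5 if $\mu\ll\mu'$, and Theorem 3.2 with (3.5) otherwise. Summing proves (4.1). Interpolating these bounds with Lemma 3.7(a) proves (4.2).

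For (4.3), the terms with $\mu$ or $\mu'$ below $\eta^{12}\nu$ are already acceptable. There are $O(\log^2(1/\eta))$ others. To these we apply Lemma 3.7(b) with parameter $\eta^2$, using $|g^{\nu/2}v|+|h_{\mu'}v|\lesssim F|v|$. ∎

For each $\nu\le\nu_0$ we write
$$\Box u_1=\chi P_1(2A^\alpha_\nu\partial_\alpha u+f_\nu),\qquad f_\nu=f+2(A^\alpha_{\nu_0}-A^\alpha_\nu)\partial_\alpha u .$$
By Lemma 4.1,
$$\Big|\int\chi f_\nu\cdot v\Big|\lesssim F^2\min(\nu^{-2\delta},\nu^{-C}\epsilon^c)\,|||v|||_\delta. \tag{4.4}$$
Let $\eta$ and $d_1\le d_*$ be small parameters, chosen at the end.

### 4.2. The flux bounds

Fix $d\le d_*$, and let $\nu=\min(d,d_1)^\ell$ and $A=A_\nu$. Apply Lemma 5.3(c) to $u_R=P_Ru_1$ and sum over the planks of level $d$. Since $u_1$ is free for $t<0$, the terms at $t=-\infty$ sum to $O(D^2)$.

With nearly optimal weights $a_R$ and suitable signs, the contribution of $f_\nu$ is $\operatorname{Im}\int\chi f_\nu\cdot\bar v$, where $v$ is as in Lemma 5.4. That lemma gives $|||v|||_\delta\lesssim d^{-\sigma-\delta}$, so (4.4) applies.

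We estimate the contribution of $A$ separately for each $R$ and $a\in\mathcal A_R$. By (5.1), $|\partial a|\lesssim d^{-1}La$, and by hypothesis $\|u_R\|_{Y_R}\lesssim d^{-2\sigma}$. Hence $|||P_\mu(\chi a\bar u_R)|||_\delta\lesssim d^{-1}$ for $\mu\approx1$, by Lemma 3.1(iii). The kernel $k$ of $P=P_RP_1$ satisfies $\int|z||k(z)|\,dz\lesssim d^{-1}$. We pair $a\bar u_R$ with
$$P(\chi A^\alpha\partial_\alpha u)=[P,\chi]A^\alpha\partial_\alpha u+\chi[P,A^\alpha]\partial_\alpha u+\chi A^\alpha\partial_\alpha u_R .$$

The first term has $L^1L^2$ norm $O(F^2\nu/d)$.

In the second, expand $A$ into the increments $A'=A_{\nu'}-A_{\nu'/2}$, $\nu'\le\nu$. The difference $A'(\cdot-z)-A'$ is the convolution of $A'$ with a kernel of $L^1$ norm $O(\nu'|z|)$. By (4.1) and translation invariance, the contribution is
$$\lesssim F^2d^{-2}\sum_{\nu'\le\nu}\nu'^{1-2\delta}.$$

For the third term, since $A^\alpha$ is real and antisymmetric,
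$$2\operatorname{Im}(\bar u_R\cdot A^\alpha\partial_\alpha u_R)=\partial_\alpha\operatorname{Im}(\bar u_R\cdot A^\alpha u_R)-\operatorname{Im}\big(\bar u_R\cdot(\partial_\alpha A^\alpha)u_R\big).$$
Integrating by parts against $\chi a$ bounds the total derivative by $O(F^2\nu d^{-2})$. The entries of $\partial_\alpha A^\alpha$ are sums of terms $\partial_\alpha g^\nu\partial^\alpha\Theta^\nu$ and $g^\nu\Box\Theta^\nu$. The former contribute $O(F^2\nu^{1/3}d^{-1})$, by Lemma 3.5 with $\lambda_3\approx\lambda_4\approx1$. The latter contribute $O(F^2\nu^{1/4}d^{-1})$, by (3.3) and (3.8).

There are $O(d^{-(n-1)/2})$ planks. Therefore
$$Y_d(u_1)^2\lesssim D^2+F^2d^{-\sigma-\delta}\min(\nu^{-2\delta},\nu^{-C}\epsilon^c)+F^2\nu^{1/4}d^{-n-2}.$$
If $d\le d_1$, use $\nu^{-2\delta}=d^{-\sigma/2}$. If $d>d_1$, use the other entry of the minimum. In both cases,
$$d^{2\sigma+2\delta}\,Y_d(\partial u_1)^2\lesssim D^2+F^2\big(d_1^{\sigma/2}+d_1^{-C}\epsilon^c\big). \tag{4.5}$$

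### 4.3. The modulation and energy bounds

First let $v$ have modulation at least $d_1$, and take $\nu=d_1^\ell$. In the pairing of $v$ with $\chi A^\alpha_\nu\partial_\alpha u$, only $Q_{\ge d_1/4}(\chi\partial u)$ contributes. Cauchy–Schwarz and (4.4) give
$$\Big|\int\Box u_1\cdot v\Big|\lesssim F^2(d_1+d_1^{-C}\epsilon^c)\,|||v|||_0. \tag{4.6}$$
We have $\|Q_d\partial u_1\|_2\lesssim d^{-1}\|Q_d\Box u_1\|_2$. By duality and Lemma 3.1(i), the constant in (4.6) therefore bounds $d^{1/2}\|Q_d\partial u_1\|_2$ for $d\ge d_1$.

It also bounds $\|Q_{\ge d_*}\partial u_1\|_{L^\infty L^2}$. Indeed, this function tends to zero as $t\to-\infty$. Duhamel's formula then leads to test functions $Q_{\ge d_*}(1_{t<t_0}V)$ with $V$ a free wave, and these are controlled by Lemma 3.1. The $L^\infty L^2$ norm of $Q_{<d_*}\partial u_1$ is bounded by (4.5) with $d=d_*$.

It remains to treat $d<d_1$. Let $v$ have frequency $1$, modulation in $[d,4d]$, and $\|v\|_2=d^{-1/2}$. Take $\nu=\eta d$ and $b^2=\sum_{\nu<\nu'\le\nu_0}b_{\nu'}^2$, so that $\|b\|^2_{L^2(\mathbb R)}\lesssim\eta^{-C}\log(1/d)$.

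Choose a partition of unity $\zeta_k(t)=\zeta(td-k)$, where $\zeta$ is a Schwartz function with Fourier support in $[-\frac1{100},\frac1{100}]$. Call $k$ *exceptional* if
$$\int_{\mathbb R}b(t)^2\langle td-k\rangle^{-2}\,dt>\eta^2 .$$
There are $N\lesssim\eta^{-C}\log(1/d)$ exceptional indices. Let $v'$ be the sum of $\zeta_kv$ over these, and let $v''=v-v'$. Both functions have modulation $\approx d$ and $L^2$ norm $O(d^{-1/2})$.

For $v'$ we use only the energy of $u$:
$$\Big|\int\Box u_1\cdot v'\Big|=\Big|\int u_1\cdot\Box v'\Big|\lesssim d\,\|v'\|_{L^1L^2}\lesssim N^{1/2}.$$
For $v''$, Bernstein's inequality in time, applied to the two half-wave profiles of $v$, gives
$$\sum_k\sup_t\,\langle td-k\rangle^{-2}\|v(t)\|^2_{L^2_x}\lesssim d\|v\|_2^2=1 .$$
Hence $\|bv''\|_2\lesssim\eta$. Also $|||v''|||_0\lesssim1$. Sum (4.3) over $\nu<\nu'\le\nu_0$, and estimate the term with $A_\nu$ by Cauchy–Schwarz as before, which gives $O(F^2\eta d^{-\delta})$. Altogether,
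$$\Big|\int\Box u_1\cdot v\Big|\lesssim F^2\big(\eta^{1/2}d^{-\delta}+\eta^{-C}\log^2(1/d)\big).$$

Combining this with (4.5) and (4.6), we obtain
$$\|\partial u_1\|_{1,\delta}\lesssim D+F^2\big(\eta^{1/2}+\eta^{-C}d_1^{\,c}+d_1^{-C}\epsilon^c\big).$$
Choose $\eta$, then $d_1$, and then the upper bound for $\epsilon$ as sufficiently large powers of $1/F$. ∎

## 5. The flux norms

Write $\partial_\omega=\omega\cdot\nabla$. The set $V(\omega,\rho)$ contains $(1\pm\rho^2)\omega$, and it contains $\omega+y$ whenever $y\perp\omega$ and $|y|\le\rho/2$. Hence
$$\rho^2|\partial_\omega a|+\rho|\nabla^\perp a|\le3La\qquad(a\in\mathcal A(\omega,\rho)). \tag{5.1}$$
Suppose that $|\omega-\omega'|\le\rho/4$ and $\rho'\le3\rho/4$. Then $V(\omega,\rho)$ contains both $V(\omega',\rho')$ and $2\omega'-\omega$. So every $a\in\mathcal A(\omega,\rho)$ lies in $\mathcal A(\omega',\rho')$ and satisfies $La\le2(\partial_t+\partial_{\omega'})a$. Thus
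$$\|u\|_{Y(\omega,\rho)}\le\sqrt2\,\|u\|_{Y(\omega',\rho')}. \tag{5.2}$$

### 5.1. Bilinear estimates

An *$(\omega,\rho)$-curve* is a Lipschitz map $\gamma:\mathbb R\to\mathbb R^n$ with $\dot\gamma\in V(\omega,\rho)$ almost everywhere.

**Lemma 5.1.** *For bounded Borel $f\ge0$,*
$$\int f|u|^2\le\|u\|^2_{Y(\omega,\rho)}\,\sup_\gamma\int_{\mathbb R}f(t,\gamma(t))\,dt,$$
*where $\gamma$ ranges over $(\omega,\rho)$-curves.*

*Proof.* Let $B$ denote the supremum. By mollification and Fatou's lemma, we may assume that $f$ is continuous. Let $a(t,x)$ be the supremum of $\int_{-\infty}^tf(s,\gamma(s))\,ds$ over curves with $\gamma(t)=x$. This function is lower semicontinuous and takes values in $[0,B]$.

Prolonging curves by segments shows that $(\partial_t+v\cdot\nabla)a\ge f$ in distributions, for each $v\in V(\omega,\rho)$. So mollifications of $a/B$ belong to $\mathcal A(\omega,\rho)$, and Fatou's lemma finishes the proof. ∎

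**Lemma 5.2.** *Let $u,u'$ have compact Fourier supports and frequencies $\lambda_1\le\lambda_2$. If $\alpha=|\omega-\omega'|\ge8\rho$, then*
$$\|P_{\lambda_0}(uu')\|_2\lesssim\min(\lambda_0,\lambda_1)^{(n-1)/2}\alpha^{-1/2}\|u\|_{Y(\omega,\rho)}\|u'\|_{Y(\omega',\rho)}.$$

*Proof.* Let $\mathbf e=(\omega-\omega')/\alpha$ and $J=[\alpha/4,3\alpha/4]$. Then $\mathbf e\cdot V(\omega,\rho)\subset J$ and $\mathbf e\cdot V(\omega',\rho)\subset-J$. Let $f(t,x)$ be the integral of $|u'(t)|^2$ over the hyperplane $x+\mathbf e^\perp$.

If $\gamma$ is an $(\omega,\rho)$-curve, then increasing Lipschitz functions of $\mathbf e\cdot(\gamma(t)-x)$ with values in $[0,1]$ belong to $\mathcal A(\omega',\rho)$. Letting them tend to a step function gives
$$\int_{\mathbb R}f(t,\gamma(t))\,dt\lesssim\alpha^{-1}\|u'\|^2_{Y(\omega',\rho)}.$$
Lemma 5.1 now bounds $\int f|u|^2$. We conclude by Bernstein's inequality on $\mathbf e^\perp$, applied to $u$ or to the product. ∎

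### 5.2. The energy inequality

Let $J_\alpha[u]=\operatorname{Im}(\bar u\cdot\partial_\alpha u)$, so that $\partial^\alpha J_\alpha=\operatorname{Im}(\bar u\cdot\Box u)$.

**Lemma 5.3.** *Let $u$ have Fourier support in a plank $R$ at frequency $\lambda$. The suprema below are over $a\in\mathcal A_R$.*

*(a) If $\|u\|_{Y_R}<\infty$, then $\lambda\|u\|^2_{Y_R}\lesssim\sup_a|\int\partial^\alpha a\,J_\alpha[u]|$.*

*(b) If $u\in L^2$, then $\lambda\|u\|^2_{Y_R}\lesssim\|\bar u\cdot\Box u\|_1$.*

*(c) If $u\in L^\infty L^2$ and $\Box u\in L^1L^2$, then*
$$\lambda\|u\|^2_{Y_R}\lesssim\limsup_{t\to-\infty}\|u(t)\|_{L^2_x}\|\partial_tu(t)\|_{L^2_x}+\sup_a\Big|\operatorname{Im}\int a\,\bar u\cdot\Box u\Big| .$$

*Proof.* We have
$$\partial^\alpha a\,\partial_\alpha u=La\,\partial_tu-\partial_\omega a\,Lu-\nabla^\perp a\cdot\nabla^\perp u. \tag{5.3}$$
Let $\tau_j=j\lambda/K$. By (2.1) and translation invariance, the operators $\partial_t-i\tau_j$, $L$ and $\nabla^\perp$ increase the $Y_R$ norm of $u$ by factors at most $C\lambda/K$, $C\theta^2\lambda$ and $C\theta\lambda$. With (5.1), this gives
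$$\int\partial^\alpha a\,J_\alpha=\tau_j\int|u|^2La+O\big(K^{-1}\lambda\|u\|^2_{Y_R}\big),$$
uniformly in $K$. For large $K$ this proves (a).

In (b), Bernstein's inequality along the integral lines of $L$ shows that $\|u\|_{Y_R}<\infty$. We then integrate by parts in (a).

For (c), apply the proof of (b) to $\zeta(\kappa t)u$, where $\zeta$ is a band-limited Schwartz function with $\zeta(0)=1$. Letting $\kappa\to0$ shows that $\|u\|_{Y_R}<\infty$. Integration by parts in (a) now produces boundary terms of size $O(\lambda\|u\|^2_{L^\infty L^2})$. To bound them, note that
$$\tau_j\|u(t)\|^2_{L^2_x}=\int_{\mathbb R^n}J_0(t)\,dx+O\big(K^{-1}\lambda\|u\|^2_{L^\infty L^2}\big),$$
and integrate $\partial^\alpha J_\alpha$ from $-\infty$ to $t$. This suffices, since $1_{(-\infty,t)}$ is a limit of differences of elements of $\mathcal A_R$. ∎

### 5.3. Test functions

**Lemma 5.4.** *Let $u$ have frequency $\lambda$, and choose $a_R\in\mathcal A_R$ for each plank of level $d$. For any signs, the function $v=\sum_R\pm P_\lambda P_R(a_RP_Ru)$ satisfies*
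$$\|v\|_{\lambda,\beta}\lesssim(\lambda/d)^{\sigma+\beta}\|u\|_{\lambda,\beta}.$$

*Proof.* We first describe how to mollify $a\in\mathcal A_R$ at a scale $r$ not exceeding the level of $R$. Let $\rho=K\theta$, and use the coordinates
$$cr\,\big(t,\ \rho^{-2}(x\cdot\omega-t),\ \rho^{-1}x^\perp\big).$$
In these coordinates $L=cr\,\partial_s$, where $s$ is the first coordinate, and (5.1) bounds the full gradient of $a$ by $C\partial_sa$. Let $k$ be a Schwartz probability density with Fourier support in the unit ball, and let $k^*$ be $k*\langle\cdot\rangle^{-n-2}$, normalised to integral one. Then $\tilde a=a*k$ and $a^*=a*k^*$ lie in $\mathcal A_R$, and
$$r|a-\tilde a|+L\tilde a\lesssim La^*. \tag{5.4}$$

To see this, note that for $|z''|\le1$, both $a(z)$ and $a(z-z')$ lie between the values of $a$ at $z+z''\pm C\langle z'\rangle e_s$. Averaging in $z''$ bounds their difference by a multiple of the integral of $\partial_sa$ over the ball $B(z,C\langle z'\rangle)$. Integrating against $k(z')$, and using $k\lesssim k^*\approx\langle\cdot\rangle^{-n-2}$, proves (5.4).

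It follows that $\|(a-\tilde a)w\|_2\lesssim r^{-1/2}\|w\|_{Y_R}$. Also, on $R$, multiplication by $\tilde a$ or $La^*$ changes modulations by at most $r/10$ and velocities by at most $(r/\lambda)^{1/2}$.

We now estimate $v$. Spatial orthogonality gives $\|v\|_{L^\infty L^2}\lesssim Y_d(u)$.

Let $r\le d$, and mollify at scale $r$. Replacing $a_RP_Ru$ by $\tilde a_RP_RQ_{<r/16}u$ changes $v$ by $O(r^{-1/2}(Y_d(u)+X_{r/16}(u)))$ in $L^2$. The new sum has modulation below $r$, and each plank of level $r$ meets $O(1)$ of the planks $R$. So the argument of Lemma 3.1(ii) gives
$$N_r(v)\lesssim N_{r/16}(u)+Y_d(u).$$

Let $r>d$. Then $X_r(v)=0$, and we show that $Y_r(v)\lesssim Y_d(u)$. For a plank $R'$ of level $r$, write $w=P_{R'}v=\sum w_R$. By (5.2), $\|w_R\|_{Y_{R'}}\lesssim\|P_Ru\|_{Y_R}$. Take $a\in\mathcal A_{R'}$ and mollify it at scale $d$. Then
$$\int\partial^\alpha a\,J_\alpha[w]=\int\partial^\alpha\tilde a\,J_\alpha[w]-\int(a-\tilde a)\operatorname{Im}(\bar w\cdot\Box w).$$
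Let $L$, $\theta$ and $\perp$ now refer to $R'$. By (5.3) and (5.4), the last expression is bounded by a multiple of
$$\int La^*\,|w|\,\big(|\partial_tw|+\theta^{-2}|Lw|+\theta^{-1}|\nabla^\perp w|+d^{-1}|\Box w|\big).$$
Each of these four operators acts on $w_R$ by a kernel of $L^1$ norm $O(\lambda)$. Because of the Fourier support of $La^*$, the $w_R$ are almost orthogonal with respect to this weight. So the integral is $O(\lambda\sum\|w_R\|^2_{Y_{R'}})$. Apply Lemma 5.3(a) and sum over $R'$. ∎

## 6. Composition with smooth functions

We prove Proposition 2.3, allowing implicit constants to contain powers of $E$. For functions on $\mathbb R^n$, let $[f]=\sup_\mu c_\mu^{-1}\mu^{n/2}\|f_\mu\|_{L^2}$. We use the standard product and composition estimates [1, Chapter 2], whose proofs are unchanged by the envelope:
$$[ff']\lesssim\|f\|_{L^\infty}[f']+[f]\|f'\|_{L^\infty},\qquad[\tilde G(f)]\lesssim1\ \text{ if }[f]\lesssim1 .$$
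Here $\tilde G$ denotes any smooth function that is bounded with its derivatives. In addition, suppose that $\|f'_\mu\|_{L^2}\le\mu^{1-n/2}c_\mu(1+\mu/d)^\beta$ with $\beta\le\sigma$. Then
$$\|P_\lambda(ff')\|_{L^2}\lesssim(\|f\|_{L^\infty}+[f])\,\lambda^{1-n/2}c_\lambda(1+\lambda/d)^\beta. \tag{6.1}$$
This follows from Hölder's and Bernstein's inequalities; the high-high sum converges because $n-1>\frac14+\sigma$. Since $\partial G(\Theta)=G'(\Theta)\partial\Theta$, these facts give the $L^\infty L^2$ bound.

Fix $d$, and let $k$ be the kernel of $u\mapsto u^d$. Put $h=\Theta-\Theta^d$, $p_z=\Theta^d(\cdot-z)$ and $H_z=\Theta-p_z$. Expand $G'(\Theta)$ about $p_z$ and integrate against $k(z)\,dz$. In tensor notation,
$$G'(\Theta)=\sum_{j=0}^6g_jh^j+\mathcal E,\qquad\mathcal E=\int k(z)\,\tilde G(p_z,\Theta)H_z^7\,dz,$$
where each $g_j$ is a finite sum of terms $\int k(z)\tilde G(p_z)(\Theta^d-p_z)^i\,dz$.

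Expanding the last power shows that $g_j$ has Fourier support in $|(\tau,\xi)|\lesssim d$. Since $\|\Theta^d-p_z\|_\infty\lesssim d|z|$, we also have $\|g_j\|_\infty+\sup_t[g_j]\lesssim1$.

We have $\|P_\mu H_z\|_{\mu,\delta}\lesssim\min(1,\mu(|z|+d^{-1}))$. By (3.4), $\|H_z\|_{L^qL^\infty}\lesssim(|z|+d^{-1})^{1/q}$ for $q=12$ and $q=14$. At each time,
$$\|\mathcal E\|_{L^\infty_x}+[\mathcal E]\lesssim\int|k(z)|\big(\|H_z\|_{L^\infty_x}^6+\|H_z\|_{L^\infty_x}^7\big)\,dz,$$
and the right side has $L^2_t$ norm $O(d^{-1/2})$. By (6.1) and Lemma 3.1(i),
$$\lambda^{n/2}N_{Cd}(P_\lambda(\mathcal E\,\partial\Theta))\lesssim\lambda c_\lambda .$$

Finally, $\|h_\mu\|_{\mu,\delta}\lesssim c_\mu\min(1,\mu/d)$. Theorem 3.2 and induction on $j$ give
$$\|P_\mu(h^j\partial\Theta)\|_{\mu,\delta}\lesssim\mu c_\mu\log^j(2+\mu/d).$$
Each logarithm comes from summing the lower frequencies of $h$, and the high-high sums converge because $n-\frac23>\frac54$. As $\delta<\sigma$, we conclude that
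$$\lambda^{n/2}N_{Cd}\big(P_\lambda(g_jh^j\partial\Theta)\big)\lesssim\lambda c_\lambda(1+\lambda/d)^\sigma .$$
For $Cd\le d_*\lambda$ this is Lemma 3.1(ii). For larger $d$ only $X_{Cd}$ is present. We may then insert $Q_{\ge d}$ in front of $h^j\partial\Theta$, and use the proof of (6.1) with this factor in $L^2_t$. ∎

## 7. Concentration along tubes

### 7.1. An inverse theorem

**Lemma 7.1.** *Let $\|u\|_{1,\sigma}\le1$, and suppose that all velocities in the Fourier support of $u$ have distance at least $\alpha$ from $\omega_0$. Let $\rho\le c\alpha$ and $0<\eta\le\alpha\le1$. There is a function $b\ge0$ with $\|b\|_2+\|b\|_{L^2L^\infty}\lesssim\eta^{-C}$ such that, for all $v$,*
$$\|(|u|-b)_+\,v\|_2\le\eta\,\|v\|_{Y(\omega_0,\rho)}.$$

*Proof.* Let $\theta=c\eta^{10}$ and $d=\theta^2$. Write $U=Q_{<d}u=\sum u_R$, where $u_R=P_Ru$. Then $\sum\|u_R\|^2_{Y_R}\lesssim\theta^{-8\sigma}$. Put
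$$|x|_R=|x\cdot\omega|+\theta|x^\perp|,\qquad k_R(x)=\theta^{n-1}(1+|x|_R)^{-n-3}.$$
The Fourier support of $u_R$ gives $|u_R(t)|^2\lesssim k_R*|u_R(t)|^2$.

Let $\gamma$ be an $(\omega,K\theta)$-curve and $\gamma'$ an $(\omega_0,\rho)$-curve. Then $(\dot\gamma-\dot\gamma')\cdot\omega\gtrsim\alpha^2$, so
$$\int_{\mathbb R}k_R(\gamma-\gamma')\,dt\lesssim\alpha^{-2}\theta^{n-1}. \tag{7.1}$$
On the set where $|\gamma-\gamma'|_R>1/\theta$, this bound improves by a factor $\theta$. By (7.1) and Lemma 5.1,
$$\int_{\mathbb R}(k_R*|u_R|^2)(t,\gamma'(t))\,dt\lesssim\alpha^{-2}\theta^{n-1}\|u_R\|^2_{Y_R}. \tag{7.2}$$

Choose $(\omega_0,\rho)$-curves $\gamma_1,\gamma_2,\dots$, for as long as possible, so that
$$\int_{I_j}|U(t,\gamma_j(t))|^2\,dt>\eta^2,\qquad I_j=\{t:|\gamma_j(t)-\gamma_i(t)|>\theta^{-4}\text{ for all }i<j\}.$$
Suppose that the process stops before $N=\lceil\theta^{-1/2}\rceil$ steps. Let $\Omega$ be the union of the tubes $|x-\gamma_j(t)|\le\theta^{-4}$, and take $b=|Q_{\ge d}u|+|U|1_\Omega$. The bounds on $b$ follow from $X_d(u)\lesssim d^{-\sigma}$ and (7.2). The product bound follows from Lemma 5.1. It remains to rule out $N$ steps.

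Call two points *$R$-linked* if their difference is a nonzero multiple of $(1,v)$ with $|v-\omega|_R\le C\theta^2$. We claim that a given point $z$ is $R$-linked to the graph of a given $\gamma_i$ for only $O(1)$ of the planks occurring in $U$.

Indeed, let $z+t_k(1,v_k)$, $k=1,2$, be two such points of the graph, with $|t_2|\le|t_1|$. Then $|1-|v_k|^2|\lesssim\theta^2$. Their difference is $s(1,v)$, where $|v-\omega_0|\le2\rho$ and $|1-|v|^2|\lesssim\rho^2$. Taking Minkowski squares,
$$t_2^2(1-|v_2|^2)=t_1^2(1-|v_1|^2)+2st_1(1-v\cdot v_1)+s^2(1-|v|^2).$$
Here $1-v\cdot v_1\gtrsim\alpha^2\gg\rho^2$ and $|s|\le2|t_1|$. Hence $|s|\lesssim\alpha^{-2}\theta^2|t_1|\lesssim\theta|t_1|$. It follows that $|v_1-v_2|\lesssim\theta$, which proves the claim.

Let $I_j^R$ be the set of $t\in I_j$ for which $(t,\gamma_j(t))$ is not $R$-linked to any of the other graphs. Each $t\in I_j$ lies outside $I_j^R$ for only $O(N)$ planks. Thus, at $(t,\gamma_j(t))$,
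$$|U|^2\lesssim\theta^{1-n}\sum_R1_{I_j^R}(t)|u_R|^2+N\sum_R|u_R|^2. \tag{7.3}$$

The graphs of the $\gamma_j$ over $I_j$ are at mutual distance $\gtrsim\theta^{-4}$. Hence an $(\omega,K\theta)$-curve $\gamma$ can satisfy $|\gamma(t)-\gamma_j(t)|_R\le1/\theta$ at some $t\in I_j^R$ for at most one $j$; otherwise two such points would be $R$-linked. By (7.1) and its improvement,
$$\sum_j\int_{I_j^R}k_R(\gamma-\gamma_j)\,dt\lesssim\alpha^{-2}\theta^{n-1}(1+N\theta).$$
Integrate (7.3) over $I_j$ and sum in $j$. Use Lemma 5.1 and the last bound for the first term, and (7.2) for the second. We obtain
$$N\eta^2\lesssim\alpha^{-2}\theta^{-8\sigma}(1+N\theta+N^2\theta^{n-1})\lesssim\eta^{-2}\theta^{-8\sigma}.$$
This says that $\theta^{-0.42}\lesssim\eta^{-4}$, which is false if the constant in the definition of $\theta$ is small. ∎

### 7.2. Proof of Proposition 3.6

(a) All multipliers used here have kernels of $L^1$ norm $O(H^C)$. Decompose each input into planks of angular size $\theta=H^{-C}$ and a remainder of $L^2$ norm $O(H^C)$. By (3.4), products that involve a remainder are $O(H^C)$ in $L^{12/7}\cap L^2$.

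As in the proof of Theorem 3.2, a pair of planks contributes only if its directions are separated by $\alpha\gtrsim H^{-2}\gg K\theta$. Let $f$ be the corresponding product. Apply Lemma 7.1, after rescaling, and use (3.4). For every $\eta\le\alpha$, we can then write $f$ as a function of $L^2$ norm $O(H^C\eta)$ plus one of $L^{12/7}$ norm $O(H^C\eta^{-C})$. Therefore
$$|\{|f|>s\}|\lesssim H^C(\eta^2s^{-2}+\eta^{-C}s^{-12/7}).$$
For $s\le1$ choose $\eta=\alpha s^c$. The right side is then $O(H^Cs^{-p_0})$ for a fixed $p_0\in(12/7,2)$. Since $\|f\|_\infty\lesssim1$, any $p\in(p_0,2)$ works.

(b) Scale to $\mu=1$. For $d\le\eta^{10}$, the estimate follows from (3.1).

For $d\gg1$, split $u_1=u_1^{cd}+(u_1-u_1^{cd})$. Lemma 3.1(ii) and the smallness of $\|u_1\|_\infty$ handle the first part. The second has $L^2L^\infty$ norm $O(d^{-3/2})$, because we control $\partial u_1$. So it suffices to include in $b$ the function $\sum_{d\gg1}d^{1/2}\|(u_1-u_1^{cd})(t)\|_{L^\infty_x}$.

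In the remaining range $\eta^{10}<d\lesssim1$, we can afford factors $\eta^{-C}$. Let $d_0=\theta^2=c\eta^{10}$, and use planks of angular size $\theta$ for both inputs. As in the proof of Theorem 3.2, $Q_d(u_1u_2)$ is obtained by applying $Q_d$ to a sum of $O(\eta^{-C})$ terms of the forms
$$Q_{\ge d_0}u_1\cdot u_2,\qquad P_Ru_1\cdot Q_{\ge d_0}u_2,\qquad P_Ru_1\cdot P_{R'}Q_{\ge d_0}u_2,\qquad P_Ru_1\cdot P_{R'}u_2,$$
where $|\omega-\omega'|\gtrsim\eta^5$. For the first, include $\|Q_{\ge d_0}u_1(t)\|_{L^\infty_x}$ in $b$. The second and third are acceptable because $\|P_Ru_1\|_\infty\lesssim\eta^C$.

For the last, apply Lemma 7.1 with a large power $\eta'$ of $\eta$. This gives the bound
$$C\eta'\|P_{R'}u_2\|_{Y_{R'}}+\|b'(t)\,P_{R'}u_2\|_2,\qquad\|b'\|_{L^2(\mathbb R)}\lesssim\eta^{-C}.$$
The first term is acceptable. If $k$ is the kernel of $P_{R'}$, the second is $O(\|b''u_2\|_2)$, where
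$$b''(t)^2=\int|k(s,y)|\,b'(t+s)^2\,ds\,dy .$$
We include $b''$ in $b$, and finally multiply $b$ by a fixed power of $1/\eta$. ∎

## References

[1] H. Bahouri, J.-Y. Chemin and R. Danchin, *Fourier analysis and nonlinear partial differential equations*, Springer, 2011.

[2] I. Bejenaru, *A new resolution space for nonlinear Schrödinger equations and applications*, arXiv:2606.13927.

[3] T. Candy and S. Herr, *On the division problem for the wave maps equation*, arXiv:1807.02066.

[4] J.-Y. Chemin and I. Gallagher, *Large, global solutions to the Navier–Stokes equations, slowly varying in one direction*, Trans. Amer. Math. Soc. 362 (2010).

[5] E. Chiodaroli and J. Krieger, *A class of large global solutions for the wave-map equation*, arXiv:1504.05051.

[6] P. Germain, *Besov spaces and self-similar solutions for the wave-map equation*, Comm. Partial Differential Equations 33 (2008).

[7] M. Ifrim and D. Tataru, *Global solutions for 1D cubic defocusing dispersive equations: Part I*, arXiv:2205.12212.

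[8] S. Klainerman, I. Rodnianski and T. Tao, *A physical space approach to wave equation bilinear estimates*, J. Anal. Math. 87 (2002).

[9] J. Krieger, *Global regularity of wave maps from $\mathbf R^{2+1}$ to $H^2$. Small energy*, Comm. Math. Phys. 250 (2004).

[10] F. Planchon and L. Vega, *Bilinear virial identities and applications*, Ann. Sci. Éc. Norm. Supér. 42 (2009).

[11] I. Rodnianski and J. Sterbenz, *On the formation of singularities in the critical $O(3)$ $\sigma$-model*, Ann. of Math. 172 (2010).

[12] J. Sterbenz and D. Tataru, *Energy dispersed large data wave maps in $2+1$ dimensions*, Comm. Math. Phys. 298 (2010).

[13] T. Tao, *Global regularity of wave maps II. Small energy in two dimensions*, Comm. Math. Phys. 224 (2001).

[14] T. Tao, *An inverse theorem for the bilinear $L^2$ Strichartz estimate for the wave equation*, arXiv:0904.2880.

[15] D. Tataru, *On global existence and scattering for the wave maps equation*, Amer. J. Math. 123 (2001).

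[16] D. Tataru, *Rough solutions for the wave maps equation*, Amer. J. Math. 127 (2005).

[17] S. Wang and Y. Zhou, *Physical space approach to wave equation bilinear estimates revisit*, arXiv:2303.13081.

[18] T. Wolff, *A sharp bilinear cone restriction estimate*, Ann. of Math. 153 (2001).
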